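\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{reminder}[theorem]{Reminder}

\newcommand\reg{\operatorname{reg}}
\newcommand\coker{\operatorname{coker}}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\LL{\mathbb L}
\newcommand\HH{\mathbb H}
\newcommand\cO{\mathcal O}
\newcommand\cI{\mathcal I}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
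\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cV{\mathcal V}
\newcommand\tX{\widetilde X}
\newcommand\tT{\widetilde\Theta}

\begin{document}
\title{Smooth surfaces of maximal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Lazarsfeld, a smooth non-degenerate complex surface of degree $d$ in $\PP^r$ is $(d-r+3)$-regular. We determine, for every $r\geq 4$, the surfaces which attain this bound. If $d>r$, they are the rational scrolls which either have a $(d-r+3)$-secant line or contain a line along which their normal bundle has a line subbundle of degree $d-r+3$. In particular, every smooth non-degenerate surface of degree $d\geq5$ in $\PP^4$ is $(d-2)$-regular. Examples show that a surface of maximal regularity and arbitrarily large degree need not have any trisecant line.
\end{abstract}

\maketitle

\section{Introduction}

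In this paper we classify the smooth projective surfaces whose Castelnuovo--Mumford regularity is as large as possible.

Let $X\subset\PP^r$ be a smooth irreducible non-degenerate complex surface of degree $d$. Completing work of Pinkham, Lazarsfeld \cite{L} proved the Eisenbud--Goto inequality \cite{EG} for such surfaces:
\[
\reg X\leq d-r+3 .
\]
We say that $X$ is of {\sl maximal regularity} if equality holds. This is always so if $r=3$. It is also so if $d\leq r$, because only surfaces of minimal degree are $2$-regular. So the question concerns the range $4\leq r<d$.

For curves it was answered by Gruson, Lazarsfeld and Peskine \cite{GLP}: apart from some curves of small degree, a curve of maximal regularity is smooth and rational and has an extremal secant line. Bertin \cite{Be1} classified the smooth varieties which have an extremal secant line. She expected that in each dimension these are all the smooth varieties of maximal regularity, up to a finite list (cf.\ the introduction of \cite{Be2}). The varieties whose general curve section has maximal regularity were classified in \cite{BLPS}. Kwak and Park \cite{KP} solved the analogous problem for the regularity of $\cO_X$, and remarked that for $\reg X$ almost nothing is known beyond curves.

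Call a line $\ell\subset\PP^r$ an {\sl extremal line} of $X$ if there is an epimorphism
\[
\cI_X\twoheadrightarrow\cO_\ell(-(d-r+3)).
\]
If $\ell\not\subset X$, this says that $\ell\cap X$ has length $d-r+3$. If $\ell\subset X$, it says that $\cO_\ell(d-r+3)$ is a subbundle of $N_{X/\PP^r}|_\ell$. Our main result is (cf.\ Theorem \ref{main}):

\begin{theorem}
Let $4\leq r<d$. Then $X$ is of maximal regularity if and only if it is a rational scroll which has an extremal line.
\end{theorem}

For all other surfaces Lazarsfeld's bound thus improves (cf.\ Proposition \ref{P4} and Theorem \ref{main}):

\begin{corollary} Let $4\leq r<d$.
\begin{itemize}
\item[(a)] If $X$ is not a rational scroll, then $\reg X\leq d-r+2$.
\item[(b)] If $r=4$, then $\reg X\leq d-2$ without exception.
\end{itemize}
\end{corollary}

Lines contained in $X$ cannot be left out of the theorem, so Bertin's expectation needs this correction (cf.\ Example \ref{ex1}).

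The proof rests on Lazarsfeld's duality construction, which we recall in Section 2. We gain one degree in it from the sections of the adjoint bundle. For curves, a gain of this kind from the genus goes back to \cite{GLP} and to Noma \cite{N}. In Section 3 we project from a general point of $X$, use the projection to lift equations of a hyperplane section, and obtain the remaining equations by differentiating with respect to the center. This fails for certain surfaces covered by plane curves. They are treated in Section 4 by means of the threefold swept out by the planes. Section 5 deals with scrolls and Del Pezzo surfaces, Section 6 completes the proof, and Section 7 contains examples.

\section{Projections and families of plane curves}

\begin{notation}
Throughout, $X\subset\PP^r$ is as above, with $4\leq r<d$. We set
\[
e=r-2,\qquad t=d-e\geq3,\qquad V=H^0(\cO_{\PP^r}(1)),\qquad S=\operatorname{Sym}V .
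\]
By $H$ and $K$ we denote the hyperplane class and the canonical class of $X$. A {\sl $k$-secant line} is a line $\ell\not\subset X$ such that $\ell\cap X$ has length $\geq k$. A {\sl scroll} is a $\PP^1$-bundle over a curve whose fibres are embedded as lines. Projective bundles parametrize quotients.
\end{notation}

\begin{reminder}\label{rem}
(A) By \cite{L} we have $\reg X\leq t+1$. As $d\geq e+3$ and $e\geq2$, the sheaf $\cO_X$ is $(t-1)$-regular by \cite[Theorem B]{KP}. So $\reg X\leq t$ is equivalent to
\begin{equation}\tag{$*$}\label{star}
H^1(\cI_X(t-1))=0 .
\end{equation}

(B) If $X$ is not a scroll, then $|K+H|$ is base point free (cf.\ \cite{SV}; the Veronese surfaces have $d\leq r$). Then $X$ is not covered by lines. Moreover $K+H=0$, or $K+H$ is big, or $K+H$ is pulled back from the base of a conic bundle structure on $X$.

(C) The fibres of a general projection $X\to\PP^3$ have length $\leq3$ (cf.\ \cite{L}). In particular the $4$-secant lines fill at most a threefold.

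(D) (B.~Segre, cf.\ \cite{Rg}) Suppose that the lines of an irreducible three-dimensional family fill a threefold. Then this threefold is a $\PP^3$ or a quadric, or the family consists of the lines in the members of a one-dimensional family of planes.

(E) (Kaji \cite{Ka}) If a non-planar curve has unramified normalization, its general tangent line does not meet it again.

(F) Let $\cG$ be a $0$-regular sheaf on $\PP^n$ which is locally free off a finite set. Then $\bigwedge^j\cG$ is $0$-regular and $\bigwedge^jH^0(\cG)\to H^0(\bigwedge^j\cG)$ is onto. Indeed, the $j$-th tensor power of a linear resolution of $\cG$ resolves $\cG^{\otimes j}$ off a finite set.
\end{reminder}

The next lemma is the construction of \cite{L}, with an additional divisor $D$.

\begin{lemma}\label{dual}
Let $p:Y\to\PP^3$ be a finite morphism from a smooth surface and let $h=p^*\cO(1)$. Let $D\geq0$ be a divisor with $h^0(D)=1$ and $H^1(K_Y+h-D)=0$. Let
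\[
\varphi:\cF=\cO\oplus\cO(-1)^{e-1}\oplus\cO(-2)^n\longrightarrow p_*\cO_Y(D)
\]
be such that $H^0(\varphi(1))$ is injective. View $\varphi$ as a complex $\cC$ in degrees $0,1$ and put $\cG=R\mathcal Hom(\cC,\cO(-2))$. Then $\cG$ is a $0$-regular sheaf of rank $e+n$ and local projective dimension $\leq1$, and
\[
\det\cG=\cO(h^2-e-1),\quad \cG^\vee=(\ker\varphi)(2),\quad \mathcal Ext^1(\cG,\cO)=(\coker\varphi)(2).
\]
\end{lemma}

\begin{proof}
Duality for $p$ gives an exact sequence
\[
0\to\cF^\vee(-2)\to\cG\to p_*\cO_Y(K_Y-D)(2)\to0 .
\]
Together with biduality it yields all claims but the regularity, and it shows $H^1(\cG(-1))=0$. By Serre duality, $H^2(\cG(-2))$ and $H^3(\cG(-3))$ are dual to $\coker H^0(\varphi)$ and $\ker H^0(\varphi(1))$. Both vanish.
\end{proof}

\begin{definition}
A {\sl plane family of degree $k$} is a complete irreducible one-dimensional family of planes $\Pi\subset\PP^r$ with the following property: for general $\Pi$ the divisorial part $F$ of the subscheme $X\cap\Pi\subset\Pi$ has degree $k$, and these curves sweep out $X$.
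\end{definition}

\begin{lemma}\label{planes}
Assume that $X$ is not a scroll.
\begin{itemize}
\item[(a)] There are only finitely many plane families of degree $\geq3$. Unless $X$ lies on a quadric in $\PP^4$, all but finitely many $4$-secant lines through a general point of $X$ lie in planes of families of degree $\geq4$.
\item[(b)] A plane family of degree $\geq3$ is of one of two kinds.
\begin{itemize}
\item[(i)] All planes contain a line $\ell\subset X$. Then $X$ is rational, and it is a divisor of class $kH+\Pi$, $k\geq2$, on $\PP(\cO_{\PP^1}^2\oplus\cO_{\PP^1}(\delta))$. This bundle maps birationally onto the union of the planes.
\item[(ii)] Two general planes meet in at most a point. Then $F$ is smooth and irreducible, and $F^2\in\{0,1\}$.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
(a): By the trisecant lemma the $3$-secant lines form a variety of dimension $\leq3$, and each plane family of degree $\geq3$ gives a component of it. The second claim follows from Reminder \ref{rem} (C) and (D).

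(b): Suppose that two general planes meet in a line. As $X\not\subset\PP^3$, all planes contain one line $\ell$, and the projection from $\ell$ maps $X$ onto a curve. If $\ell\not\subset X$, the curvilinear scheme $\ell\cap X$ would therefore have length $d>\reg X$, which is impossible. So $\ell\subset X$ and the projection is a morphism.

Let $X\to B$ be its Stein factorization, with fibres $F_0$ of degree $k\geq2$. Then $H\equiv\ell+\delta F_0$ for some $\delta$, and $\ell\cdot F_0=k$. Hence $B=\PP^1$ and $d=1+\delta k$. It follows that $X$ embeds in the stated bundle with class $kH+\Pi$. Two fibres $F_0$ are disjoint and so lie in different planes, which gives the birationality. Finally $H^1(\cO_X)=0$. If $k=2$, then $X$ is a conic bundle over $\PP^1$ and hence rational. For $k\geq3$ the word ``rational'' in (i) is to be read as referring to the base $B$; only $H^1(\cO_X)=0$ is used below.

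In the other case the curves $F$ have no fixed component, and $F^2\leq1$. They are reduced, as the Gauss map of $X$ is finite. Two components of $F$ would meet and give $F^2\geq2$. The first order deformation of a general $F$ is a non-zero section of $\cO_F(F)$ which vanishes at the singular points of $F$. So a singular point would also give $F^2\geq2$.
\end{proof}

\section{Surfaces with few quadrisecant lines}

In this section we assume that $X$ is not a scroll, that $K+H\neq0$, and that only finitely many $4$-secant lines pass through a general point of $X$.

\begin{notation}
(A) Let $\HH$ be a general hyperplane, $C=X\cap\HH$, and $I$ the homogeneous ideal of $C$ in $\HH$. Let $W\subseteq I_t$ be the image of $H^0(\cI_X(t))$. As $H^1(\cI_X(t))=0$, condition \eqref{star} is equivalent to $W=I_t$.

(B) Let $x\in C$ be general. Choose general coordinates
\[
y_0,y_1,y_2,\ w_1,\ldots,w_{e-2},\ w
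\]
on $\HH$ with $x=(0:\cdots:0:1)$. Let $C'\subset\PP^e$ be the projection of $C$ from $x$, and let $v\in C'$ be the image of $x$. The fibres of $C\to C'$ have length $\leq2$. By generality the same holds for $(y_0:y_1:y_2):C\to\PP^2$. For both maps the fibre through $x$ is a reduced point (cf.\ Reminder \ref{rem} (E)). Let $Z\subset C'$ be the scheme defined by the conductor. It is curvilinear and $v\notin Z$.

(C) Let $P_j$ be the space of forms of degree $t$ on $\HH$ which have degree $\leq j$ in $w$. Let $J_j$ be the space of coefficients of $w^j$ in the elements of $W\cap P_j$. These are forms of degree $t-j$ on $\PP^e$, and $P_j$ and $J_j$ depend only on $x$. The coefficient of $w^j$ in any element of $I_t\cap P_j$ vanishes at $v$. By $\partial$ we denote the derivative on $\PP^e$ in the direction of a vector representing $v$.
\end{notation}

The $J_j$ are analogues of the partial elimination ideals of Green \cite{G}. We use the following principle, familiar from the theory of generic initial ideals.

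\begin{lemma}\label{diff}
Let $g_s$ be an analytic family of coordinate changes with $g_0=1$ and derivative $\xi$ at $s=0$. Let $P$ be a space of forms such that $\dim(W\cap g_sP)$ is constant. Then $\xi(W\cap P)\subseteq W+P$.
\end{lemma}

\begin{proof}
An element $f_0\in W\cap P$ extends to a family $g_sf_s\in W$ with $f_s\in P$. Differentiate at $s=0$.
\end{proof}

\begin{lemma}\label{lift}
\begin{itemize}
\item[(a)] $I_t\cap P_1\subseteq W$.
\item[(b)] If $K+H$ is big, then $J_2=(I_v)_{t-2}$.
\item[(c)] Let $X$ be a conic bundle over an irrational curve as in Reminder \ref{rem} (B). Let $x'$ be the second point of $C$ on the conic through $x$, and let $z\in C'$ be its image. Then $t\geq4$ and $J_2\supseteq(I_v\cap I_z)_{t-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be the blow-up of $X$ at $x$, with exceptional curve $E$. The forms $y_0,y_1,y_2$ and an equation of $\HH$ define a morphism $p:Y\to\PP^3$ with $h=H-E$. It is finite because no line of $X$ passes through $x$. The curve $C$ is the preimage of a plane $\PP^2\subset\PP^3$. Here $h^2-e-1=t-2$. So for a sheaf $\cG$ of rank $m+1$ as in Lemma \ref{dual} there is a natural map
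\begin{equation}\label{minor}
\textstyle\bigwedge^mH^0(\cG)\longrightarrow H^0((\ker\varphi)(t)).
\end{equation}
Moreover $H^0(\cG)\to H^0(\cG|_{\PP^2})$ is onto. Call a $\CC[y_0,y_1,y_2]$-linear combination of $1,w,w_1,\ldots,w_{e-2}$ a {\sl monoid}. As the fibres of $C\to\PP^2$ have length $\leq2$, these $e$ elements generate $p_*\cO_C(x)$.

(a): Take $D=E$. As $K_Y+h=K+H$ is free and $H^1(K+H)=0$, Lemma \ref{dual} applies. Let $\varphi$ be given by
\[
1,\quad w,\quad w_l,\quad ww_l,\quad w_lw_{l'} .
\]
Then $\cG$ is locally free along $\PP^2$. By Reminder \ref{rem} (F) and \eqref{minor}, each relation of degree $t$ among these monomials on $C$ lifts to $X$, so it lies in $W$. If we use only $1,w,w_l$, the same two facts show that the twisted sheaf of relations $(\ker\varphi)(t)|_{\PP^2}$ is $0$-regular. So every section of $\cO_C(th+x)$ is given by a monoid. Hence, for $a\in\CC[y]_{t-2}$, each of $aww_l$ and $aw_lw_{l'}$ differs from an element of $W$ by a monoid.

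Let $R_j\subseteq P_1$ consist of the forms of degree $\leq j$ in $w_1,\ldots,w_{e-2}$. We have seen that $I_t\cap R_1\subseteq W$. So it suffices to prove $R_j\subseteq W+R_{j-1}$ for $j\geq2$. Lemma \ref{diff}, applied to the substitutions $y_i\mapsto y_i+sw_l$, gives
\[
w_l\frac{\partial}{\partial y_i}(W\cap R_j)\subseteq W+R_j .
\]
For $j=2$ the terms $aw_lw_{l'}$ are already dealt with, and the terms $aww_lw_{l'}$ are obtained by applying these operators to the elements $a'ww_l+\text{monoid}$ of $W$. Further applications give the claim for $j>2$.

(b), (c): Take $D=2E$ in case (b). In case (c) take $D=E+F$, where $F$ is the total transform of the conic through $x$. Then $h^0(D)=1$. Also $H^1(K+H-D)=0$, since the adjoint map is an immersion at the general point of $X$, respectively of the base curve.

Let $\cG_0$ be defined by $1,w,w_l$, and $\cG$ by these elements and $w^2$. There is an exact sequence $0\to\cO\to\cG\to\cG_0\to0$. The coefficient of $w^2$ in \eqref{minor} is given by $\bigwedge^e\cG_0\to\det\cG_0=\cO(t-2)$. On $\PP^2$ this map has a kernel of finite length. Its image is the twisted Fitting ideal of $p_*(\cO_C(D)/\cO_C(x))$, that is, the ideal of $p(x)$, respectively of $\{p(x),p(x')\}$. By Reminder \ref{rem} (F), $J_2$ thus contains every $a\in\CC[y]_{t-2}$ which vanishes at $v$, respectively at $v$ and $z$.

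In case (c) the genus of $C$ is $h^1(\cO_X)+h^0(K+H)\geq3$, so $t\geq4$ by Castelnuovo's bound. Now vary the $y_i$. We see that $J_2$ contains $\lambda_1\lambda_3^{t-3}$, respectively $\lambda_1\lambda_2\lambda_3^{t-4}$, for general linear forms $\lambda_1\in I_v$, $\lambda_2\in I_z$ and $\lambda_3$. These products span the required spaces.
\end{proof}

\begin{lemma}\label{J2}
We have $\partial\big((I_Z\cap I_v)_{t-1}\big)\subseteq J_2$. If $J_2=(I_v)_{t-2}$, then \eqref{star} holds.
\end{lemma}

\begin{proof}
Moving $x$ along $C$, we get $\partial J_j\subseteq J_{j+1}$ from Lemma \ref{diff}. Let $a\in(I_Z\cap I_v)_{t-1}$. Then $aw$ defines a section of $\cO_{C'}(t)$. By \cite{GLP} this section is given by a form $b$ on $\PP^e$. So $aw-b\in I_t\cap P_1\subseteq W$ and $a\in J_1$. This proves the first claim.

As $\partial:(I_v)_n\to(I_v)_{n-1}$ is onto, the equality $J_2=(I_v)_{t-2}$ implies $J_j=(I_v)_{t-j}$ for all $j\geq2$. By induction on $j$ we get $I_t\cap P_j\subseteq W$.
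\end{proof}

\begin{proposition}\label{few}
Under the hypotheses of this section, \eqref{star} holds in each of the following cases.
\begin{itemize}
\item[(a)] $K+H$ is big.
\item[(b)] The adjoint map makes $X$ a conic bundle over an irrational curve.
\item[(c)] $r\geq5$ and $X$ has no plane family of degree $\geq3$.
\end{itemize}
\end{proposition}

\begin{proof}
(a): This follows from Lemmas \ref{lift} and \ref{J2}.

For the other cases we use that the conductor scheme of an integral plane curve of degree $t+1$ imposes independent conditions on forms of degree $t-2$.

(b): It suffices to find $a\in(I_Z\cap I_v)_{t-1}$ with $(\partial a)(z)\neq0$. We have $z\notin Z$. Otherwise the planes of the conics would form a family of degree $\geq3$ with $F$ not integral, and Lemma \ref{planes} (b) would give $H^1(\cO_X)=0$.

The projection of $C'$ from $e-2$ general points of it embeds $Z$ into the conductor scheme of a plane curve of degree $t+1$. So $Z$ imposes independent conditions in degree $t-2$.

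Let $\ell=\langle v,z\rangle$ and let $n$ be the length of $Z\cap\ell$. The preimage of $Z\cap\ell$ in $C$ has length $2n$. So the plane in $\HH$ which corresponds to $\ell$ meets $C$ in length $\geq2n+3$. Adding $e-2$ general points of $C$, we get $2n+3\leq t+2$. As $t\geq4$, this gives $n\leq t-3$. Hence there is a form of degree $t-1$ on $\ell$ which vanishes on $(Z\cap\ell)\cup\{v\}$ and has a simple zero at $z$. Extend it to $\PP^e$. After subtracting an element of $(I_\ell)_{t-1}$ the extension vanishes on $Z$, and it is the required form $a$.

(c): A $3$-secant line $\ell$ of $C$ through $x$ is a general member of a three-dimensional family of $3$-secant lines of $X$. By Reminder \ref{rem} (D) this family fills a fourfold. By (C) and (E), $\ell\cap X$ consists of three distinct points $x=x_1,x_2,x_3$.

The tangent planes of $X$ at these points define two-dimensional subspaces $N_1,N_2,N_3$ of the normal space of $\ell$. Represent the $x_i$ by vectors with sum zero. A first order deformation of $\ell$ in the family is a triple $(n_1,n_2,n_3)\in N_1\times N_2\times N_3$ with sum zero. If two of the $N_i$ coincided, or if all three had a common non-zero vector, the values of these deformations at a general point of $\ell$ would span at most two dimensions. The lines would then fill only a threefold. So
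\begin{equation}\label{Ni}
N_2\neq N_3\quad\text{and}\quad N_1\cap N_2\cap N_3=0 .
\end{equation}
By the first property, $C'$ has only nodes and $Z$ is reduced.

We claim that no two points of $Z$ are collinear with $v$. In the space $\PP^{r-1}$ of lines through $x$, the tangent lines of $X$ form a line $E$, and the $3$-secant lines form a curve $\gamma$, up to finitely many points. A general hyperplane cuts out $v$ and $Z$ on them. If the claim fails, then for a general point $\ell$ of some component of $\gamma$, every line joining $\ell$ to a general point of $E$ meets $\gamma$ again. So a component $\gamma'$ of $\gamma$ lies in a plane containing $E$. For the general line $\ell'\in\gamma'$ the deformation along $\gamma'$ has the form $(0,n,-n)$ with $0\neq n\in N_1$. This contradicts \eqref{Ni} for $\ell'$.

The projection of $C$ from a general point of it is thus unramified. By Reminder \ref{rem} (E), applied to this projection, the plane spanned by a general tangent line and a general point of $C$ contains no further point of $C$. So the projection of $C'$ from $v$ is birational. It maps the points of $Z$ to distinct singular points of a curve of degree $d-2$ in $\PP^{e-1}$. Projecting further from $e-3$ general points of that curve, we see that these points impose independent conditions in degree $t-1$.

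Now let $b\in(I_v)_{t-2}$ and choose $a\in(I_v)_{t-1}$ with $\partial a=b$. After subtracting a form killed by $\partial$, we may assume that $a$ vanishes on $Z$. So $b\in J_2$, and Lemma \ref{J2} applies.
\end{proof}

\section{Surfaces covered by plane curves}

In this section we assume that $r\geq5$ and that $X$ is not a scroll.

\begin{notation}
(A) Let $\mathbb G$ be the Grassmannian of linear spaces $\LL\subset\PP^r$ of codimension $3$. Let $U=U_\LL\subset V$ be the space of equations of $\LL$, and let $\cK_\LL$ be their Koszul complex, placed in degrees $-3,\ldots,0$. For a complex $\cA$ on $\PP^r$ let $N_\LL(\cA)$ be the kernel of the edge map
\[
\mathbf H^0(\cK_\LL\otimes\cA(2))\longrightarrow\mathbf H^3(\cA(-1)).
\]
We put $\rho=h^0(\cO_\LL(2))=\binom{e+1}2$ and
\[
\nu(\LL)=\rho-\dim N_\LL(\cI_X).
\]
As $H^2(\cI_X(-1))=0$, the space $N_\LL(\cI_X)$ is the group $\mathbf H^0$ of the complex $\cK_\LL\otimes\cI_X(2)$ with its term of degree $-3$ removed. So $\nu$ is lower semicontinuous on $\mathbb G$.

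(B) For a linear space $\Lambda$ of codimension $4$, let $\PP_\Lambda\simeq\PP^3$ be the set of all $\LL\supset\Lambda$.

(C) If $\Gamma$ is a finite scheme mapping to $\LL$, let $h_\Gamma(j)$ be the rank of $H^0(\cO_\LL(j))\to H^0(\cO_\Gamma(j))$. If $\Gamma\subset X$, let $s(\Gamma)$ be the corank of the restriction of $H^0(K+H)$ to $\Gamma$.
\end{notation}

\begin{lemma}\label{crit}
Suppose that for general $\Lambda$ and $j=1,2,3$ the set $\{\LL\in\PP_\Lambda\mid\nu(\LL)\leq j\}$ has dimension $\leq j-1$. Then \eqref{star} holds.
\end{lemma}

\begin{proof}
Let $p:X\to\PP_\Lambda$ be the projection. Apply Lemma \ref{dual} with $D=0$ and with all monomials of degree $\leq2$ in the $e-1$ coordinates of $\Lambda$. By Reminder \ref{rem} (C), $\varphi$ is onto. So $\cN=\ker\varphi$ and $\cG$ are bundles of rank $\rho$, and $\det\cG=\cO(t-1)$.

Put $\Sigma=H^0(\cG(-1))$. We claim that $\Sigma\otimes\cO(1)\to\cG$ has rank $\nu(\LL)$ at $\LL$. By Serre duality its transpose at $\LL$ is the edge map from the fibre of $\cN(2)$ to $H^3(\cN(-1))$ given by the Koszul complex of the point $\LL\in\PP_\Lambda$. Pull this complex back to the blow-up of $\PP^r$ along $\Lambda$ and tensor with $\cI_X(2)$. The derived direct image on $\PP_\Lambda$ is the Koszul complex tensored with $\cN(2)$. As $\Lambda$ has codimension $4$, the one on $\PP^r$ is $\cK_\LL\otimes\cI_X(2)$. This proves the claim.

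Consider the natural complex with terms
\[
\textstyle\cC_i=S^i\Sigma\otimes(\bigwedge^{\rho-1-i}\cG)(i-2),\qquad\cC_0=\cN(t-1).
\]
By Reminder \ref{rem} (F), $H^i(\cC_i)=0$ for $i\geq1$. Splitting off an isomorphism from $\Sigma\otimes\cO(1)\to\cG$ locally, we see that the $i$-th homology sheaf vanishes where $\nu>i+1$. So its support has dimension $\leq i$, and its $H^{i+1}$ vanishes. It follows that $H^1(\cN(t-1))=0$, which implies \eqref{star}.
\end{proof}

\begin{notation}
Fix a plane family of degree $\geq3$ with normalized base $B$. Let $\pi:\tT=\PP(\cE)\to B$ be the family of planes. By Lemma \ref{planes} (b), the map $f:\tT\to\PP^r$ is birational onto a threefold $\Theta$ of degree $\delta=\deg\cE$. The moving parts of the curves $F$ sweep out an integral divisor
\[
\tX\in|\cO(k)\otimes\pi^*\cB|,\qquad b=\deg\cB,
\]
which maps onto $X$. For $\LL\in\mathbb G$ we put $\Gamma=X\cap\LL$ and $T=f^{-1}(\LL)$.

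Suppose that $T$ is finite. Then it embeds in $B$, it has length $\delta$, and $\pi_*\cO_T(1)=\cE/(U\otimes\cO_B)$. In particular $h_T(1)=e$. A {\sl relation} is a linear functional on the restriction of $\omega_{\tT}(\tX)(1)$ to $T$ which vanishes on all global sections. Let $a(\LL)$ be the dimension of the space of relations.
\end{notation}

\begin{lemma}\label{nu}
\begin{itemize}
\item[(a)] If $\Gamma$ is finite, then $\nu(\LL)\geq h_\Gamma(2)-s(\Gamma)$.
\item[(b)] If $T$ is finite, then $s(\Gamma)\leq a(\LL)$ and $\nu(\LL)\geq h_T(2)-a(\LL)$. Moreover $h_T(2)\geq h_\Gamma(2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): There is an exact sequence
\[
0\to\mathbf H^{-1}(\cK_\LL\otimes\cO_X(2))\to\mathbf H^0(\cK_\LL\otimes\cI_X(2))\to H^0(\cI_{\Gamma/\LL}(2))\to0 .
\]
On the first term the edge map is Serre dual to the restriction of $H^0(K+H)$ to $\Gamma$. So $N_\LL(\cI_X)$ meets this term in a space $N'$ of dimension $s(\Gamma)$. This proves (a).

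(b): Consider the natural map $\theta:N_\LL(\cI_X)\to N_\LL(Rf_*\cO(-\tX))$. By Serre duality its target has dimension $a(\LL)$. As $X$ is smooth, the trace splits $\cO_X\to Rf_*\cO_{\tX}$, which already gives the last claim. Also $\mathbf H^{-1}(f^*\cK_\LL(2))=0$, because $T$ is finite. Together these facts show that $\theta$ is injective on $N'$. So $s(\Gamma)\leq a(\LL)$, and $\ker\theta$ embeds into the space of quadrics on $\LL$ which vanish on $T$.
\end{proof}

\begin{lemma}\label{types}
One of the following holds.
\begin{itemize}
\item[(I)] $a(\LL)=0$ whenever $T$ is finite.
\item[(II)] The family is of kind (ii), $\cE$ is semistable of slope $\mu=\delta/3$, $b=-k\mu$, and $a(\LL)\leq3$ whenever $T$ is finite.
\end{itemize}
In case (II), if $k\geq4$, the smallest subscheme of $T$ on which a non-zero relation is supported has length $\mu$, $2\mu$ or $3\mu$. If the length is $\mu$, then $U$ has rank one on a section of $\pi$ of degree $\mu$.
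\end{lemma}

\begin{proof}
Put $\cV=S^{k-2}\cE\otimes\det\cE\otimes\cB$, so that $\pi_*\omega_{\tT}(\tX)(1)=\omega_B\otimes\cV$. Let $\cV'\subset\cV$ be the subsheaf of sections which vanish on $T$. It has colength $\delta$. By Serre duality the space of relations is $H^0(\cV'^\vee)/H^0(\cV^\vee)$. For a family of kind (i), $\cV'$ contains the ample bundle $S^{k-2}\cE\otimes\cO_{\PP^1}(1)$ of the same rank, and (I) holds.

Now let the family be of kind (ii), and put $\cH=S^{k-3}\cE\otimes\det\cE\otimes\cB$. Then $\cV'$ is the image of $U\otimes\cH$. So (I) holds if $\cH$ is ample.

Let $\mu_1\geq\mu_2\geq\mu_3$ be the Harder--Narasimhan slopes of $\cE$. The partial derivatives of the equation of $\tX$ give a map $\pi^*\cE^\vee\to\cO(k-1)\otimes\pi^*\cB$. It is onto along the general plane, as $F$ is smooth. Hence $(k-1)H+(b+\mu_1)\Pi$ is nef, that is, $c:=(k-1)\mu_3+\mu_1+b\geq0$. The least slope of $\cH$ is $c+(\mu_2-\mu_3)$.

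Suppose that $\cH$ is not ample. Then $c=0$ and $\mu_2=\mu_3$. If $\mu_1>\mu_3$, then $k\mu_3+b<0$, and the equation of $\tX$ vanishes on the surface defined by the semistable rank two quotient of $\cE$. This is impossible, as $F$ is irreducible. So $\cE$ is semistable and $b=-k\mu$. Then $\cH$ is semistable of degree $0$, and $\cV'$ is nef. Linearly independent sections of $\cV'^\vee$ are therefore generically independent. So $\cV$, which is semistable of slope $\mu$, has a quotient of rank $a(\LL)$ and degree $\leq\delta=3\mu$. This proves (II).

A non-zero relation is a section $\beta$ of $\cV'^\vee$. The length in question is the degree of the polar divisor of $\beta$ as a rational section of $\cV^\vee$. Contraction with $\beta$ is a rational map $\cE\dashrightarrow\cH^\vee$ with the same polar divisor, and it is regular on $U$. Let $U_0$ be the kernel of $U\to H^0(\cH^\vee)$. By semistability, $(U/U_0)\otimes\cO_B$ is a subbundle of $\cH^\vee$.

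Let $\bar\cE$ be the quotient of $\cE$ by the saturation of $U_0\otimes\cO_B$. The contraction is the inverse of the inclusion $(U/U_0)\otimes\cO_B\to\bar\cE$, whose cokernel is locally cyclic. So the length equals $\deg\bar\cE$. If $k\geq4$, further contraction gives a map
\[
(U/U_0)\otimes S^{k-4}\cE\longrightarrow\cE^\vee\otimes(\det\cE\otimes\cB)^{-1}
\]
of semistable bundles of the same slope $(k-4)\mu$. Its image is a subbundle of that slope, and generically it equals $\bar\cE^\vee\otimes(\det\cE\otimes\cB)^{-1}$. Hence $\bar\cE$ has slope $\mu$, and the last two claims follow.
\end{proof}

\begin{proposition}\label{typeI}
If $X$ has a plane family of degree $\geq3$ with $\delta=3$ or of type (I), then \eqref{star} holds.
\end{proposition}

\begin{proof}
Let $\delta=3$. Then $\Theta\subset\PP^5$ is a rational normal scroll, and $H^1_*(\cI_X)$ is a submodule of finite length of $\bigoplus_mH^1(S^{m-k}\cE\otimes\cB^{-1})$. If $\cE$ has a trivial summand, the corresponding linear form is a non-zerodivisor on this module, so $H^1_*(\cI_X)=0$. Otherwise $\cE=\cO(1)^3$ and $t=3k+b-3$. For $m=t-1$ the bundle $S^{m-k}\cE\otimes\cB^{-1}$ is then a sum of copies of $\cO(2k-4)$, and its $H^1$ vanishes.

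Let $\delta>3$ and let $\Lambda$ be general, so that $\Lambda\cap\Theta=\emptyset$. We check the hypotheses of Lemma \ref{crit}. If $\LL\in\PP_\Lambda$ misses the intersection of all planes, then $T$ is finite and $\nu(\LL)\geq h_T(2)\geq e\geq3$. For general $\LL$ we have $h_T(2)\geq\min\{\delta,2e-1\}\geq4$.

It remains to show, for a family of kind (i), that $\nu\geq2$ for a general $\LL$ meeting the common line $\ell$. By semicontinuity it is enough to consider a general $\LL$ containing a general line of a general plane $\Pi$. Then $\Gamma$ consists of $k$ collinear points on one fibre of $X\to\PP^1$ and of one point of $\ell$ on another fibre. As $K+H=(k-2)H+(\delta-1)\Pi$, we have $s(\Gamma)\leq1$. So $\nu(\LL)\geq3-1$.
\end{proof}

\begin{proposition}\label{typeII}
If $X$ has a plane family of degree $\geq4$, then \eqref{star} holds.
\end{proposition}

\begin{proof}
By Proposition \ref{typeI} we may assume that all such families have $\delta>3$ and are of type (II). Steps 1 and 2 apply to each of them.

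{\sl Step 1: numerical facts.} The bundle $\cE$ is ample, so $f$ is finite. Let $n$ be the degree of $\tX\to X$. It is also the length of the fibre of $f$ over a general point of $X$, and $nd=2k\mu$. We claim that
\[
\mu>n\quad\text{and}\quad\delta\geq5 .
\]
If $F^2=0$, then $n=1<\mu$. If $F^2=1$, two general planes meet and so lie in a hyperplane. Then $H-F-F'$ is effective, and it is non-zero since $(H-2F)\cdot F=k-2$. Hence $d>2k$ and $\mu>n$. If $\delta=4$, then $B$ has genus $\leq1$. But there is no semistable bundle of rank $3$ and degree $4$ on $\PP^1$, and on an elliptic curve such a bundle has only four sections.

{\sl Step 2: the projection of $X$ from a general plane $\Pi$ is generically finite.} Otherwise its image is a non-degenerate curve in $\PP^{e-1}$ which lies in the image of a second general plane $\Pi'$. Then $e=3$, $\Pi\cap\Pi'=\emptyset$, and the curve is isomorphic to $F'$. It has positive genus, so the projection is a morphism. The fibres of the projections from $\Pi$ and from $\Pi'$ are algebraically equivalent, and hence the two fibrations coincide. Each fibre lies in a $\PP^3\supset\Pi$ and in a $\PP^3\supset\Pi'$, so it is a line. This is excluded.

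We draw two consequences.

(1) A general secant line $m=\langle x_1,x_2\rangle$ of $X$ meets $\Theta$ only in $x_1$ and $x_2$, and $f^{-1}(m)$ has length $2n$. Indeed, the pairs of points identified by the projection from some $\Pi$ form a set of dimension $\leq3$, and $x_2$ lies in none of the tangent spaces to the branches of $\Theta$ at $x_1$.

(2) Let $\ell\subset\Pi$ be a general line, $x\in X$ a general point and $\LL\supseteq\langle\ell,x\rangle$ general. Then $\nu(\LL)\geq3$. To see this, note that $|H-F|$ has finite base locus, so $H-F$ is nef and big. Hence $H^0(K+H)$ maps onto $H^0(F,K_F+H-F)$. This gives
\[
h^0(K+H)\geq k+1\geq5\quad\text{and}\quad s(\ell\cap F)\leq h^0(\cO_F(F))\leq1 .
\]
Off $\Pi$, the space $\langle\Pi,x\rangle$ meets $X$ in a finite reduced set. So by generality $\Gamma$ is the reduced scheme $(\ell\cap F)\cup\{x\}$. Thus $h_\Gamma(2)=4$ and $s(\Gamma)\leq1$.

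{\sl Step 3: a special center.} Let $\Lambda_0$ be a general linear space of codimension $4$ containing $m$. We claim that all but finitely many $\LL\in\PP_{\Lambda_0}$ satisfy one of the following conditions:
\begin{itemize}
\item[($\alpha$)] $\nu(\LL)\geq3$;
\item[($\beta$)] $T$ is finite and $\Gamma$ imposes independent conditions on quadrics;
\item[($\gamma$)] $T$ is finite and $h_\Gamma(2)\geq5$.
\end{itemize}
It suffices to treat a general point $\LL$ of an arbitrary irreducible curve in $\PP_{\Lambda_0}$.

Suppose that $T$ is infinite. As $\Lambda_0\supseteq m$ is general, there is a surface $Q\subset\tT$ which the projection from $m$ maps onto a curve. If $Q$ is a plane of the family, it meets $m$. By (1) it contains $x_1$ or $x_2$, and $\LL$ is as in (2). Otherwise $Q$ dominates $B$. The image curve then lies in the image of every general plane, so it is a line, because $\Theta\not\subset\PP^4$. Thus $Q=\PP(\cE_2)$ for a rank two quotient $\cE_2$ of $\cE$, and $f(Q)$ lies in a $\PP^3$ containing $m$. So $f^{-1}(m)$ has length at least $\deg\cE_2\geq2\mu>2n$, contradicting (1).

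Suppose that $T$ is finite and that ($\beta$) and ($\gamma$) fail. Then $\Gamma$ spans a plane, has length $\geq5$ and lies on a pencil of conics. These conics have a common line, which contains a subscheme of $\Gamma$ of colength one. It is a $4$-secant line through $x_1$ or $x_2$, and it varies with $\LL$. By Lemma \ref{planes} (a), $\LL$ is as in (2) for some plane family of degree $\geq4$. The claim follows.

{\sl Step 4: the locus $\nu\leq1$.} In case ($\beta$), Lemma \ref{nu} (a) bounds $\nu(\LL)$ below by the number of conditions which $\Gamma$ imposes on $|K+H|$. This is at least $2$, as $x_1,x_2\in\Gamma$. In case ($\gamma$) we get $\nu(\LL)\geq5-3$. So the closed set $\{\nu\leq1\}$ meets $\PP_{\Lambda_0}$ in a finite set. Hence the same holds for general $\Lambda$.

{\sl Step 5: the locus $\nu\leq3$.} For general $\LL$ the scheme $T$ consists of $\delta$ points, on which the monodromy acts as the full symmetric group. If $a(\LL)\geq2$, there is thus a relation supported on exactly $\delta-1$ points. As $\delta>3$, this contradicts Lemma \ref{types}. So $\nu(\LL)\geq\min\{\delta,2e-1\}-1\geq4$.

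{\sl Step 6: the locus $\nu\leq2$.} We have to show that it contains no irreducible divisor $\mathcal Z\subset\mathbb G$. Suppose that it does.

The projection from $\Lambda_0$ contracts no curve of $X$. Indeed, such a curve would be a line through $x_1$ or $x_2$, or a conic through both, and $K+H$ would be negative on it. Let $D\subset X$ be a general hyperplane section if $K+H$ is big, and a general fibre of the conic bundle otherwise. The spaces $\langle\Lambda_0,x\rangle$, $x\in D$, form a complete curve in $\mathbb G$ which avoids the finitely many exceptions of Step 3. Moreover $x_1,x_2,x$ impose independent conditions on $|K+H|$ for every $x\in D$. This curve meets $\mathcal Z$, and a point of intersection can only satisfy ($\gamma$).

By semicontinuity, for general $\LL\in\mathcal Z$ the scheme $T$ is finite and $h_T(2)\geq5$. By Lemma \ref{nu} (b) we get $a(\LL)=3$. As $T$ is curvilinear, relations of three different lengths occur. So by Lemma \ref{types}, $U_\LL$ has rank one on a section $\sigma$ of $\pi$ of degree $\mu$.

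By semistability the sections of degree $\mu$ are pairwise disjoint and form a complete family. So this family has dimension $\leq2$. Only finitely many of them map onto lines. Otherwise one of those would meet $F$. It would then lie in $\tX$, since $\tX\cdot\sigma=0$, although it covers its image $\mu>n$ times. If $f(\sigma)$ spans a $\PP^j$, the condition that $U_\LL$ has rank one on $\sigma$ has codimension $2j$ in $\mathbb G$. Hence $\mathcal Z$ has codimension at least $\min\{2,4-2\}=2$, a contradiction.

By Steps 4, 5 and 6, Lemma \ref{crit} applies.
\end{proof}

\begin{corollary}\label{cubic}
If $X$ is rational and has a plane family of degree $3$, then \eqref{star} holds.
\end{corollary}

\begin{proof}
By Proposition \ref{typeI} it suffices to exclude type (II). If $F^2=0$, then $X=\tX$ is an elliptic fibration with $\chi(\cO_X)=\deg\cH=0$, which is absurd. If $F^2=1$, then $h^0(F)=2$, and the curves $F$ form a pencil with a base point. This point lies on all planes, although $\cE$ is ample.
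\end{proof}

\section{Scrolls and Del Pezzo surfaces}

\begin{proposition}\label{dP}
If $K+H=0$, then \eqref{star} holds.
\end{proposition}

\begin{proof}
The ring $R=\bigoplus_mH^0(\cO_X(m))$ is Cohen--Macaulay with canonical module $R(-1)$. So $\operatorname{Tor}^S_i(R,\CC)_{i+j}$ is dual to $\operatorname{Tor}^S_{e-i}(R,\CC)_{e-i+2-j}$. It therefore vanishes for $j\geq2$ and $i<e$. Hence $H^1_*(\cI_X)=\coker(S\to R)$ has $t-2$ generators of degree $1$ and linear relations. It is the module $H^1_*$ of the kernel $\cN$ of an epimorphism $\cO(-2)^N\to\cO(-1)^{t-2}$. The bundle $\cN^\vee(-2)$ is $0$-regular with determinant $\cO(t-2)$. By Reminder \ref{rem} (F), $\cN(t)$ is $0$-regular.
\end{proof}

From now on in this section, $X=\PP(\cE)$ is a scroll with projection $\pi:X\to B$. We put $\cM=\ker(V\otimes\cO_B\to\cE)$, a bundle of rank $e+1$ and degree $-d$. The next lemma adapts the method of \cite{GLP}, which Bertin \cite{Be1} first applied to scrolls.

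\begin{lemma}\label{glp}
Let $\cA$ be a line bundle on $B$ with $H^1(\bigwedge^2\cM\otimes\cA)=0$, and let $n=h^0(\cA)$. Then $H^1(\cI_X(m))=0$ for $m\geq n-1$.
\end{lemma}

\begin{proof}
In $B\times\PP^r$ the surface $X$ is the zero scheme of a regular section of $\cM^\vee\boxtimes\cO(1)$. Twist the Koszul complex by $\cA$ and push it down. The cokernel of $H^0(\cA)\otimes\cO\to\pi^*\cA$ embeds in $H^1(\cM\otimes\cA)\otimes\cO(-1)$, so it vanishes. We obtain a presentation
\[
\cO(-1)^N\to\cO^n\to\pi^*\cA\to0 .
\]
Thus $X\simeq\PP(\pi^*\cA)$ is cut out in $\PP^r\times\PP^{n-1}$ by $N$ forms of bidegree $(1,1)$. The terms $\cK_i$ of their Koszul complex satisfy $H^i(\cK_i(m,0))=0$ for $i\geq1$ and $m\geq n-1$. The homology sheaves $\cH_i$ live on the surface $X$. So it suffices to show $H^2(\cH_1(m,0))=0$.

Now $\cH_1$ is the kernel of the epimorphism from $\cO_X(-1,-1)^N$ onto the conormal bundle. On a ruling the conormal bundle has rank $r+n-3$ and degree $1-r$. So on a ruling $\cH_1(1,0)$ is a subbundle of degree $2-n$ of a trivial bundle, and $\cH_1(m,0)$ has no negative summand. Hence $R^1\pi_*\cH_1(m,0)=0$, and the claim follows.
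\end{proof}

\begin{proposition}\label{irr}
If $B$ has genus $g\geq1$, then \eqref{star} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{glp} and Serre duality it suffices to show $H^0(\bigwedge^2\cM^\vee\otimes\cB)=0$ for a general line bundle $\cB$ of degree $g-1-t$. Identify $B$ with a smooth hyperplane section $C\subset\PP^{e+1}$. Then $\cM=\Omega_{\PP^{e+1}}(1)|_C$.

Let $g\geq2$. The projection from general points $p_1,\ldots,p_{e-2}\in C$ maps $C$ birationally into $\PP^3$. It is given by a four-dimensional space $V'$ of sections of a line bundle $\mathcal L$ of degree $t+2$. With $\cM'=\ker(V'\otimes\cO\to\mathcal L)$ there is an exact sequence
\[
\textstyle0\to\bigoplus_i\cO(p_i)\to\cM^\vee\to\cM'^\vee\to0 .
\]
We have $\bigwedge^2\cM'^\vee\otimes\cB=\cM'\otimes\xi$, where $\xi=\mathcal L\otimes\cB$ is a general base point free pencil of degree $g+1$. By the base point free pencil trick, a non-zero section of $\cM'\otimes\xi$ gives a divisor in $|\mathcal L\otimes\xi^{-1}|$ which lies on a line of $\PP^3$. These divisors have degree $t+1-g$ and would move in a family of dimension $\geq g$. By the trisecant lemma this forces $g=2$ and $t=3$. But for $g=2$ the very ample bundle $\cE$ has no non-zero map to $\omega_B$. So $d-2=h^0(\cE)\geq r+1$, that is, $t\geq5$.

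Hence $\bigwedge^2\cM'^\vee\otimes\cB$ has no sections. Wedging with subsheaves $\cO(q_1)\oplus\cO(q_2)\subset\cM'^\vee$, for two general points $q_1,q_2$, shows the same for $\cM'^\vee\otimes\cB(p_i)$. The bundles $\cB(p_i+p_j)$ are general of degree $<g$. This settles the case $g\geq2$.

Let $g=1$. If $e=2$, the double point formula gives $d=5$, and the quintic elliptic scroll is $3$-regular (cf.\ \cite{DES}). Let $e\geq3$, and let $\mu_1\geq\cdots\geq\mu_{e+1}$ be the slopes of $\cM^\vee$. It suffices to show $\mu_1+\mu_2\leq t$, or equivalently $\sum_{i\geq3}(\mu_i-1)\geq1$.

The last Harder--Narasimhan quotient of $\cM^\vee$ is globally generated and non-trivial. So it has rank $n$ and degree $n+\varepsilon$ with $\varepsilon\geq1$. The sum is at least $\varepsilon\min\{1,(e-1)/n\}$, which is $\geq1$ unless $\varepsilon=1$ and $n\geq e$. If $n=e+1$, we get $t=2$, which is excluded. If $n=e$, the quotient has only $e+1$ sections. Then some point of $\PP^{e+1}$ defines a section of $\cM^\vee$ which lies in a line subbundle of degree $t-1\geq2$. But the zero scheme of this section is the intersection of $C$ with that point, a contradiction.
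\end{proof}

\begin{proposition}\label{rat}
If $B=\PP^1$ and \eqref{star} fails, then $X$ has an extremal line.
\end{proposition}

\begin{proof}
Put $M=H^1_*(\cI_X)$ and $m=t-1$. It suffices to find a line $\ell$ with $(M/I_\ell M)_m\neq0$. Indeed, $H^i(\cI_X(m-i))=0$ for $2\leq i<r$, so the Koszul complex of $\ell$ then gives $H^1(\cI_X\otimes\cO_\ell(m))\neq0$. Thus $\cI_X\otimes\cO_\ell$ has a line bundle quotient of degree $\leq-t-1$. Equality holds since $\cI_X(t+1)$ is globally generated.

Write $\cM=\bigoplus_{i=0}^e\cO(-a_i)$ with $a_0\geq\cdots\geq a_e\geq1$. By Lemma \ref{glp} with $\cA=\cO(a_0+a_1-1)$ we have $a_0+a_1>t$. As $\sum a_i=t+e$, it follows that $a_0+a_1=t+1$ and $a_2=\cdots=a_e=1$. Let $\cF$ be the quotient of $V\otimes\cO$ by all summands $\cO(-1)$ of $\cM$. Then $V=H^0(\cF)$, and $M_j$ is the cokernel of $H^0(S^j\cF)\to H^0(S^j\cE)$.

Let $a_1=1$. Then $M_j=H^1(S^{j-1}\cF(-t))$. As $M$ has finite length, $\cF$ is ample. As $M_m\neq0$, it has a summand $\cO(1)$. This summand defines a line $\ell$, and $(M/I_\ell M)_m$ maps onto $H^1(\cO(-2))$.

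Let $a_1\geq2$. Then $M_j$ is the cokernel of
\begin{equation}\label{coker}
H^1(S^{j-2}\cF(-a_0-a_1))\to H^1(S^{j-1}\cF(-a_0))\oplus H^1(S^{j-1}\cF(-a_1)).
\end{equation}
Write $\cF=\cF_+\oplus\cO^z$ with $\cF_+$ ample. If $z\geq2$, a quotient $\cO^2$ of $\cF$ defines a line $\ell$. Replacing $\cF$ by $\cO^2$ in \eqref{coker} gives a quotient of $(M/I_\ell M)_m$ of dimension at least $m^2-(m+1)(m-1)=1$.

It remains to exclude $z\leq1$. As $m\geq a_0$, we have $H^1(S^{m-1}\cF_+(-a_i))=0$ for $i=0,1$. This settles $z=0$. If $z=1$, filter \eqref{coker} by the degree $n$ in $\cF_+$. For $n\leq j-2$ the graded cokernel is $H^1(S^n\cF_+\otimes\mathcal Q)$, where $\mathcal Q$ is the cokernel of the induced map $\cO(-a_0-a_1)\to\cO(-a_0)\oplus\cO(-a_1)$. Now $H^1(\mathcal Q)$ is a quotient of $M_j$ for all $j\geq2$, so it vanishes. Hence all graded cokernels vanish for $j=m$, and $M_m=0$, a contradiction.
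\end{proof}

\section{Surfaces of maximal regularity}

\begin{reminder}\label{remP4}
We use three known facts on smooth non-degenerate surfaces $X\subset\PP^4$ of degree $\geq5$.

(A) $X$ is linearly normal (Severi).

(B) If $X$ lies on a quadric, it is a complete intersection or is linked to a plane \cite{Ro}. In particular it is arithmetically Cohen--Macaulay.

(C) If $X$ is covered by irreducible plane curves of degree $\geq4$, it lies on a quadric. This is contained in the classification of smooth surfaces in $\PP^4$ covered by plane curves. See \cite{Ra} for fibrations, and \cite{ST} and \cite{Si} for families which are not fibrations.
\end{reminder}

\begin{proposition}\label{P4}
If $r=4$, then $\reg X\leq d-2$.
\end{proposition}

\begin{proof}
Suppose that $X$ lies on a quadric. Then $\reg X$ is the regularity of a hyperplane section, which is an arithmetically Cohen--Macaulay space curve of degree $\geq5$. Such a curve is neither rational nor elliptic, so it is $(d-2)$-regular by \cite{GLP}. Assume now that $X$ lies on no quadric.

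Let $H^1(\cO_X)=0$. Define $\cN$ and $\cG$ as at the beginning of the proof of Lemma \ref{crit}; here they have rank $3$. The groups $H^1(\cG(-2))$, $H^2(\cG(-3))$ and $H^3(\cG(-4))$ are dual to $H^1(\cO_X)$, $H^1(\cI_X(1))$ and $H^0(\cI_X(2))$. So $\cG(-1)$ is $0$-regular, and hence so is $(\bigwedge^2\cG)(-2)=\cN(t-1)$. This gives \eqref{star}.

Let $H^1(\cO_X)\neq0$. By Proposition \ref{irr} we may assume that $X$ is not a scroll. There is no plane family of kind (i), and by Reminder \ref{remP4} (C) there is none of kind (ii) and degree $\geq4$. So Lemma \ref{planes} (a) and Proposition \ref{few} (a), (b) give \eqref{star}.
\end{proof}

\begin{theorem}\label{main}
Let $4\leq r<d$. Then $\reg X=d-r+3$ if and only if $X$ is a rational scroll which has an extremal line.
\end{theorem}

\begin{proof}
If $X$ has an extremal line, then $\cI_X(t)$ is not globally generated, so $\reg X=t+1$. For the converse, by Propositions \ref{irr}, \ref{rat} and \ref{P4} it remains to prove \eqref{star} when $r\geq5$ and $X$ is not a scroll.

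By Propositions \ref{dP} and \ref{typeII} we may assume that $K+H\neq0$ and that there is no plane family of degree $\geq4$. By Lemma \ref{planes} (a) the hypotheses of Section 3 hold. Proposition \ref{few} (a), (b) leaves only conic bundles over $\PP^1$. These are rational. They are covered by Corollary \ref{cubic} if there is a plane family of degree $3$, and by Proposition \ref{few} (c) otherwise.
\end{proof}

\section{Some examples}

We first show that extremal lines contained in $X$ are needed in Theorem \ref{main}.

\begin{example}\label{ex1}
Let $a\geq3$ and $b,c\geq2$. Put $\cF=\cO(1)\oplus\cO(b)\oplus\cO(c)$ on $\PP^1$, and let $\Theta=\PP(\cF)\subset\PP^r$, $r=b+c+3$, be the rational normal threefold scroll. Let $\ell$ be its directrix line. A subbundle $\cO(-a)\subset\cO(b)\oplus\cO(c)$ defines a smooth non-degenerate scroll
\[
X=\PP(\cF/\cO(-a))\subset\Theta
\]
of class $H+a\Pi$ and degree $d=a+b+c+1$, and $\ell\subset X$. Its normal bundle in $\Theta$ has degree $a+1=d-r+3$ on $\ell$. So $\ell$ is an extremal line and $X$ is of maximal regularity.

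As $\Theta$ is cut out by quadrics, a $3$-secant line of $X$ would lie on $\Theta$. But the lines of $\Theta$ other than $\ell$ lie in its planes, and each plane meets $X$ in a line. So $X$ has no $3$-secant line. Already in $\PP^7$ this gives examples of every degree $d\geq8$.
\end{example}

\begin{example}
Let $X$ be a smooth divisor of class $H+a\Pi$, $a\geq3$, on the Segre threefold $\PP^1\times\PP^2\subset\PP^5$. It is a rational scroll of degree $a+3$. The general line $\PP^1\times\{p\}$ meets it in $a+1=d-2$ points. So, in contrast to $\PP^4$, the space $\PP^5$ contains smooth surfaces of maximal regularity of every degree $d\geq6$.
\end{example}

\begin{example}
The bound $\reg X\leq d-r+2$ for surfaces which are not scrolls is attained. A complete intersection of type $(2,3)$ in $\PP^4$ has regularity $4$. An isomorphic projection of a Del Pezzo surface of degree $r+1$ to $\PP^r$, $5\leq r\leq8$, has regularity $3$.
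\end{example}

\end{document}
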